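\documentclass[11pt,letterpaper]{amsart}
\usepackage{mathtools,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\operatorname{T}}
\newcommand{\rmax}{r_{\max}}

\begin{document}
\title{Maximal tensor rank barely exceeds generic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every real or complex $n_1\times\dots\times n_d$ tensor has rank at most $N/m+(d+1)^3m^3$, where $N=n_1\cdots n_d$ and $m=n_1+\dots+n_d-d+1$. As $N/m$ is a lower bound for the generic rank, the maximal and generic ranks differ by at most a polynomial in $n_1+\dots+n_d$, even though both grow exponentially with $d$. For $n\times n\times n$ tensors we show that the maximal rank is $n^2/3+\Theta(n)$, which replaces the recent error term $O(n^{3/2})$ of Buczy\'nski and Micha\l ek by its true order. In this case the decomposition can be chosen to depend analytically on the tensor, with terms of polynomially bounded norm, and it can be computed to any accuracy in deterministic polynomial time. In the opposite direction, for every $r$ from $2$ to $n^2/3-O(n)$ there is a nonempty open set of real $n\times n\times n$ tensors with no best rank-$r$ approximation, and the analogous statement holds in every higher order. The generic rank is therefore, asymptotically, the threshold at which low-rank tensor approximation becomes solvable for all data.
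\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic task in nonlinear approximation is to fit a function of $d$ variables by a sum of $r$ separable functions. On a finite grid the function is a tensor $A\in\KK^{n_1}\otimes\dots\otimes\KK^{n_d}$, with $\KK=\RR$ or $\CC$, and the task is the \emph{best rank-$r$ approximation problem}
\begin{equation}\label{eq:main}
\inf_{v^i_j\in\KK^{n_j}}\Bigl\lVert A-\sum_{i=1}^r v^i_1\otimes\dots\otimes v^i_d\Bigr\rVert ,
\end{equation}
where the norm is the $\ell^2$-norm. Throughout this article $d\ge3$ and every $n_j\ge2$.

The infimum in \eqref{eq:main} need not be attained. Qi, Micha\l ek, and Lim \cite{QML} proved that over $\CC$ it is attained for almost every $A$. Over $\RR$ the failures can have positive volume, as shown by de Silva and Lim \cite{dSL} for $r=2$; see also \cite{Ste} for tensors with two slices, and \cite{EDL} for existence guarantees near tensors of small rank. This leaves the question of how many terms one must allow before \eqref{eq:main} has a solution for \emph{every} $A$, or even for almost every real $A$.

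Two numbers are relevant. The \emph{generic rank} $r_g$ is the rank of a general complex tensor of the given format. The \emph{maximal rank} $\rmax^\KK$ is the largest rank of a tensor of that format over $\KK$; from this value on, every tensor is its own best approximation. Write
\[
N\coloneqq n_1\cdots n_d,\qquad m\coloneqq n_1+\dots+n_d-d+1 .
\]
A rank-one tensor depends on $m$ parameters, and so $N/m\le r_g\le\rmax^\KK$.

The generic rank is always close to this parameter count. For $n\times n\times n$ tensors with $n\ge4$ it equals $\lceil N/m\rceil$, by the work of Strassen and Lickteig \cite{Str,Lic}, and in every format $r_g\le N/m+m$, by a theorem of Taveira Blomenhofer and Casarotti \cite{BC}. The maximal rank is harder to control, since special tensors can have larger rank than general ones. Blekherman and Teitler \cite{BT} proved that $\rmax^\KK\le2r_g$ in every format. For $n\times n\times n$ tensors the record was for a long time $n(n+1)/2$, due to Atkinson and Stephens \cite{AS} over $\CC$ and to Sumi, Miyazaki, and Sakata \cite{SMS} over $\RR$. Very recently Buczy\'nski and Micha\l ek \cite{BM} found the leading term for three-way tensors, showing that $\rmax^\KK=n^2/3+O(n^{3/2})$.

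Our main result, Theorem~\ref{thm:all}, is that in \emph{every} format
\begin{equation}\label{eq:all}
\frac Nm\le r_g\le\rmax^\KK\le\frac Nm+(d+1)^3m^3 .
\end{equation}
The error is additive, and it is a polynomial of fixed degree in the size of a single rank-one term. For $2\times\dots\times2$ tensors, for example, the maximal rank is $2^d/(d+1)+O(d^6)$. For $n\times\dots\times n$ tensors of any fixed order it is $r_g+O(n^3)$, while $r_g$ grows like $n^{d-1}$.

When $d$ is three or four, \eqref{eq:all} says little. A second construction, in Theorem~\ref{thm:shape}, gives $\rmax^\KK=n^{d-1}/d+O(n^{d-2})$. In particular,
\begin{equation}\label{eq:cube}
\rmax^\KK(n,n,n)=\frac{n^2}{3}+\Theta(n).
\end{equation}
We will see in Section~\ref{sec:stable} that these decompositions are stable and efficiently computable, and that any differentiable choice of decomposition must exceed the generic rank by a linear number of terms.

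In Section~\ref{sec:approx} we return to \eqref{eq:main} and show that over $\RR$ it has no solution on a nonempty open set for every $r$ with $2\le r\le n^{d-1}/d-O(n^{d-2})$. Together these results answer the question above for $n\times\dots\times n$ tensors, up to a relative error $O(1/n)$.

Our upper bounds rest on a principle that is also used in \cite{BT,BM}: rank is invariant under scaling, so it is enough to decompose all tensors near zero. We therefore look for about $N/m$ rank-one tensors whose tangent spaces span everything and whose sum has very small rank. General rank-one tensors have the first property and lack the second. We will arrange the terms so that spanning can be checked by conditions that each involve only a few of them. It then suffices to take the terms from a small number of polynomial curves, at parameter values of product form, and this forces the sum to have small rank.

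\section{Null configurations}\label{sec:null}

\subsection*{Notations and terminologies}
Let $V=V_1\otimes\dots\otimes V_d$ with $V_j=\KK^{n_j}$, and write $[n]=\{1,\dots,n\}$. For a tuple $v=(v_1,\dots,v_d)$ we set $x(v)\coloneqq v_1\otimes\dots\otimes v_d$, and we let $x^{(j)}(v)$ be the same product with $v_j$ omitted. A \emph{$j$-fiber} is a subspace of the form $V_j\otimes x^{(j)}(v)$. In such expressions the factor from $V_j$ is always understood to sit in the $j$th position. The \emph{tangent space}
\[
\T(v)\coloneqq\sum_{j=1}^d V_j\otimes x^{(j)}(v)
\]
is the image of the differential of $x$ at $v$. It has dimension $m$ when $x(v)\ne0$.

A \emph{configuration} of size $r$ is a list of tuples $Z=(v^1,\dots,v^r)$. Put
\[
F(Z)\coloneqq x(v^1)+\dots+x(v^r),\qquad \T(Z)\coloneqq\T(v^1)+\dots+\T(v^r).
\]
We call $Z$ \emph{null} if $F(Z)=0$ and \emph{spanning} if $\T(Z)=V$. Let $r_0=r_0(n_1,\dots,n_d)$ be the least size of a real configuration that is both null and spanning. By applying coordinate projections one sees that $r_0$ is nondecreasing in each $n_j$.

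The word \emph{general} refers to a nonempty Zariski open subset of an affine space; every such subset contains real points. Subspaces are \emph{independent modulo} $W$ if their sum with $W$ is direct. Since the rank-one tensors span $V$, a general one lies outside any given proper subspace. Hence $k$ general rank-one tensors are independent modulo a given subspace of codimension at least $k$, and they span $V$ modulo a given subspace of codimension at most $k$. We use this fact without further comment. For tangent spaces we use the following case of the main theorem of \cite{BC}, restated by means of Terracini's lemma.

\begin{theorem}[Taveira Blomenhofer--Casarotti]\label{thm:BC}
If $r\le N/m-m$, then the tangent spaces at $r$ general tuples are independent.
\end{theorem}

The next lemma is the scaling principle mentioned in the introduction.

\begin{lemma}\label{lem:null}
For $\KK=\RR$ and $\KK=\CC$, we have $\rmax^\KK\le r_0$.
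\end{lemma}
\begin{proof}
At a real null spanning configuration of size $r$, the map $F$ takes the value $0$ and has surjective differential, over either field. Its image therefore contains a neighborhood of $0$. The image is the set of tensors of rank at most $r$, which is invariant under scaling, so it is all of $V$.
\end{proof}

It will be enough to construct configurations that are nearly null and nearly spanning.

\begin{lemma}\label{lem:complete}
Let $Z$ be a real configuration of size $r_1$. Suppose that $F(Z)$ has real rank at most $r_2$, and that $V$ is the sum of $\T(Z)$ and $r_3$ real fibers. Then $r_0\le r_1+r_2+r_3$.
\end{lemma}
\begin{proof}
Append to $Z$ a decomposition of $-F(Z)$ with $r_2$ terms. For each of the fibers $V_j\otimes x^{(j)}(v)$, append the tuple obtained from $v$ by replacing $v_j$ with $0$. Its product is zero and its tangent space is that fiber.
\end{proof}

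Taking $Z$ empty gives the trivial bound $r_0\le n_1\cdots n_{d-1}$.

\section{Maximal rank in arbitrary formats}\label{sec:all}

In this section and the next, all vector spaces are real.

\begin{theorem}\label{thm:all}
In every format,
\[
\max\{\rmax^\RR,\rmax^\CC\}\le r_0\le\frac Nm+(d+1)^3m^3 .
\]
\end{theorem}

We first look at a special case in which the configuration can be written down. Let all $n_j=2$, with basis $e_0,e_1$, and let $d+1$ be a power of two. Let $H\subseteq\mathbb F_2^d$ be the Hamming code. The tangent space at a basis tensor $e_\iota$, $\iota\in\mathbb F_2^d$, is spanned by the basis tensors within Hamming distance one of $\iota$. The $2^d/(d+1)$ codewords therefore form a spanning configuration, as observed in \cite{CGG}. Their sum has very small rank, because
\[
\sum_{\iota\in H}e_\iota=\frac1{d+1}\sum_{y\in H^\perp}\;\bigotimes_{j=1}^d\bigl(e_0+(-1)^{y_j}e_1\bigr)
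\]
and $H^\perp$ has $d+1$ elements. Thus $r_0\le 2^d/(d+1)+d+1$.

Perfect codes do not exist in most formats. In their place we use several levels of terms, each level filling most of the space left by the previous one. The specialization to coordinate slices in Step~3 below is a standard device in the study of generic rank \cite{Str,Lic,AOP}.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Order the factors so that $n_d$ is the largest dimension. For $t\le d$ let
\[
U_t\coloneqq V_1\otimes\dots\otimes V_t,\qquad N_t\coloneqq\dim U_t,\qquad m_t\coloneqq1+\sum_{j\le t}(n_j-1),
\]
so that general tangent spaces in $U_t$ have dimension $m_t$. Put $\kappa\coloneqq d+1$. Since $m\le\kappa(n_d-1)$, we have
\begin{equation}\label{eq:slack}
\kappa(m-m_t)\ge m\qquad\text{for all } t\le d-1 .
\end{equation}
If $N_{d-2}<\kappa m^2$, then $r_0\le N_{d-1}<\kappa m^3$ and we are done. Otherwise let $t_0$ be the least index with $N_{t_0}\ge\kappa m^2$. Then $2\le t_0\le d-2$. The \emph{levels} are the integers $t_0,\dots,d-1$.

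\smallskip
\emph{Step 1: The number of terms at each level.} For each level $t$ define
\[
c_t\coloneqq\lceil N_t/m\rceil-\kappa,\qquad k_{t_0}\coloneqq c_{t_0},\qquad k_t\coloneqq c_t-n_tc_{t-1}\quad(t>t_0).
\]
Clearly $k_{t_0}\ge0$. The inequalities $n\lceil y\rceil-(n-1)\le\lceil ny\rceil\le n\lceil y\rceil$ give
\begin{equation}\label{eq:kt}
0\le k_t\le\kappa(n_t-1)\qquad(t>t_0).
\end{equation}
By \eqref{eq:slack} and the definition of $c_s$, any two levels $s,t$ satisfy
\begin{equation}\label{eq:room}
\kappa m_t\le(\kappa-1)m\le N_s-c_sm\le\kappa m .
\end{equation}
Moreover, by \eqref{eq:slack} and the choice of $t_0$,
\[
\frac{N_{t_0}}{m_{t_0}}-\frac{N_{t_0}}m\ge\frac{N_{t_0}}{\kappa m_{t_0}}\ge m\ge m_{t_0}+1 ,
\]
and hence
\begin{equation}\label{eq:base}
k_{t_0}+\kappa\le N_{t_0}/m_{t_0}-m_{t_0}.
\end{equation}

\smallskip
\emph{Step 2: The configuration.} Let $I_t\coloneqq[n_{t+1}]\times\dots\times[n_d]$. For $\iota=(\iota_{t+1},\dots,\iota_d)\in I_t$ put
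\[
e_\iota\coloneqq e_{\iota_{t+1}}\otimes\dots\otimes e_{\iota_d},\qquad\theta_\iota\coloneqq\prod_{j>t}p_j^{\,\iota_j},
\]
where $p_j$ is the $j$th prime. The numbers $\theta_\iota$, $\iota\in I_t$, are distinct. Write $\iota'\sim\iota$ if the two indices differ in exactly one position. Each $\iota\in I_t$ has $m-m_t$ such neighbors.

At level $t$ we will choose $k_t$ polynomial curves
\[
\gamma_{t,1},\dots,\gamma_{t,k_t}\colon\RR\to V_1\times\dots\times V_t
\]
of degree at most $m-1$. The configuration $Z$ consists of the tuples
\[
\bigl(\gamma_{t,a}(\theta_\iota),\,e_{\iota_{t+1}},\dots,e_{\iota_d}\bigr),\qquad t_0\le t\le d-1,\quad a\in[k_t],\quad\iota\in I_t .
\]
Its size is the telescoping sum
\begin{equation}\label{eq:size}
\sum_t k_t\,\frac N{N_t}=c_{d-1}n_d\le\frac Nm .
\end{equation}

The tangent space at $(v,e_{\iota_{t+1}},\dots,e_{\iota_d})$ is $\T(v)\otimes e_\iota+\sum_{\iota'\sim\iota}\RR\,x(v)\otimes e_{\iota'}$. So the tangent spaces of level $t$ add up to $\bigoplus_\iota E_{t,\iota}\otimes e_\iota$, where
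\[
E_{t,\iota}\coloneqq\sum_{a=1}^{k_t}\Bigl(\T\bigl(\gamma_{t,a}(\theta_\iota)\bigr)+\sum_{\iota'\sim\iota}\RR\,x\bigl(\gamma_{t,a}(\theta_{\iota'})\bigr)\Bigr)\subseteq U_t .
\]
The tangent spaces of all levels up to $t$ add up to $\bigoplus_\iota W_{t,\iota}\otimes e_\iota$, where
\[
W_{t,\iota}\coloneqq W'_{t,\iota}+E_{t,\iota},\qquad W'_{t_0,\iota}\coloneqq0,\qquad W'_{t,\iota}\coloneqq\bigoplus_{l=1}^{n_t}W_{t-1,(l,\iota)}\otimes e_l\quad(t>t_0).
\]

\smallskip
\emph{Step 3: The configuration is nearly spanning.} We choose the curves level by level so that for every $\iota\in I_t$:
\begin{enumerate}[\upshape (a)]
\item $\dim W_{t,\iota}=c_tm$;
\item $\kappa$ general tangent spaces in $U_t$ are independent modulo $W_{t,\iota}$.
\end{enumerate}
Suppose that this has been done for the levels below $t$, and fix $\iota\in I_t$. Then $\dim W'_{t,\iota}=(c_t-k_t)m$.

We claim that $k_t+\kappa$ general tangent spaces in $U_t$ are independent modulo $W'_{t,\iota}$. For $t=t_0$ this follows from \eqref{eq:base} and Theorem~\ref{thm:BC}. For $t>t_0$, consider the $\kappa n_t$ special tuples $(u^{l,h},e_l)$ with $l\in[n_t]$ and $h\in[\kappa]$, where the $u^{l,h}\in V_1\times\dots\times V_{t-1}$ are general. The sum of $W'_{t,\iota}$ and their tangent spaces splits over the slices $U_{t-1}\otimes e_l$, and its part in the $l$th slice is
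\[
W_{t-1,(l,\iota)}+\sum_{h}\T(u^{l,h})+\sum_{l'\ne l}\sum_h\RR\,x(u^{l',h}).
\]
The $\kappa$ tangent spaces here are independent modulo $W_{t-1,(l,\iota)}$ by (b) at level $t-1$. The dimensions of all the summands add up to
\[
c_{t-1}m+\kappa m_{t-1}+\kappa(n_t-1)=c_{t-1}m+\kappa m_t,
\]
which is at most $N_{t-1}$ by \eqref{eq:room}. There is thus room for the remaining general rank-one tensors, and the sum is direct. So the $\kappa n_t$ special tangent spaces are independent modulo $W'_{t,\iota}$, and the same holds for general ones. The claim follows because $k_t+\kappa\le\kappa n_t$ by \eqref{eq:kt}.

Now add $k_t(m-m_t)$ general rank-one tensors of $U_t$ to $W'_{t,\iota}$ and the $k_t+\kappa$ tangent spaces. The sum stays direct, since by \eqref{eq:room}
\[
(c_t-k_t)m+(k_t+\kappa)m_t+k_t(m-m_t)=c_tm+\kappa m_t\le N_t .
\]
The space $E_{t,\iota}$ involves each curve at only $1+m-m_t\le m$ distinct parameter values. By Lagrange interpolation, the values of a curve of degree at most $m-1$ at these parameters can be prescribed arbitrarily. Hence (a) and (b) hold at our fixed $\iota$ for a general choice of the curves of level $t$. As $I_t$ is finite, a general choice works for all $\iota$ at once. This completes the induction.

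At the last level we obtain $\T(Z)=\bigoplus_{l=1}^{n_d}W_{d-1,l}\otimes e_l$, where each $W_{d-1,l}$ has codimension at most $\kappa m$ in $U_{d-1}$ by \eqref{eq:room}. A general list of $\kappa m$ rank-one tensors spans $U_{d-1}$ modulo each of these subspaces. Therefore $V$ is the sum of $\T(Z)$ and $\kappa m$ fibers in the $d$th direction.

\smallskip
\emph{Step 4: The configuration is nearly null.} Expand
\[
S_t(\theta)\coloneqq\sum_{a=1}^{k_t}x\bigl(\gamma_{t,a}(\theta)\bigr)=\sum_{h=0}^{dm-1}\theta^hS_{t,h},\qquad S_{t,h}\in U_t .
\]
Because $\theta_\iota$ is a product of functions of the individual entries of $\iota$, the contribution of level $t$ to $F(Z)$ is
\[
\sum_{\iota\in I_t}S_t(\theta_\iota)\otimes e_\iota=\sum_{h=0}^{dm-1}S_{t,h}\otimes\bigotimes_{j>t}\Bigl(\sum_{i=1}^{n_j}p_j^{\,ih}e_i\Bigr).
\]
Its rank is at most $\sum_h\rank S_{t,h}$. At the first level we use $\rank S_{t_0,h}\le N_{t_0-1}<\kappa m^2$. At the other levels we use that $S_{t,h}$ is a linear combination of $dm$ values of $S_t$, so that $\rank S_{t,h}\le dm\,k_t$. By \eqref{eq:kt},
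\[
\rank F(Z)\le d\kappa m^3+(dm)^2\kappa\sum_{t}(n_t-1)\le(d+d^2)\kappa m^3 .
\]
Together with \eqref{eq:size} and Step~3, Lemma~\ref{lem:complete} gives
\[
r_0\le\frac Nm+(d+d^2)\kappa m^3+\kappa m\le\frac Nm+(d+1)^3m^3 .
\]
The bound on the maximal ranks follows from Lemma~\ref{lem:null}.
\end{proof}

\section{Maximal rank in formats of fixed shape}\label{sec:shape}

We now fix $d$ and positive integers $a_1,\dots,a_d$, and consider the formats $(a_1n,\dots,a_dn)$. Implied constants in this section and the next depend only on $a_1,\dots,a_d$.

\begin{theorem}\label{thm:shape}
In the format $(a_1n,\dots,a_dn)$, each of $\rmax^\RR$, $\rmax^\CC$, and $r_0$ equals
\[
\frac{a_1\cdots a_d}{a_1+\dots+a_d}\,n^{d-1}+O(n^{d-2}).
\]
\end{theorem}

Since $n^3/(3n-2)\ge n^2/3+2n/9$, the case $a_1=a_2=a_3=1$ gives \eqref{eq:cube}.

The proof cuts the tensor into cells of constant size and fills almost every cell exactly with fibers that come from other cells. We begin with a single cell. Put
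\[
a\coloneqq a_1+\dots+a_d,\qquad a'\coloneqq a-a_d,\qquad s_j\coloneqq aa'a_j,\qquad k\coloneqq\frac{s_1\cdots s_d}{s_1+\dots+s_d},
\]
and let $C_j\coloneqq\RR^{s_j}$. As $d\ge3$, the number $k/s_j=a^{d-3}(a')^{d-2}\prod_{i\ne j}a_i$ is an integer for each $j$. For $n\times n\times n$ tensors the cell is $6\times6\times6$ and $k=12$.

\begin{lemma}\label{lem:cell}
The space $C_1\otimes\dots\otimes C_d$ is a direct sum of fibers, exactly $k$ in each direction.
\end{lemma}
\begin{proof}
Let $Q\coloneqq C_1\otimes\dots\otimes C_{d-1}$. Then $\dim Q=ka/a_d$, so $\dim Q-k=ka'/a_d$. For $j<d$ this number is divisible by $s_j$, so there is a subspace $Q_j\subseteq Q$ of codimension $k$ that is a direct sum of coordinate $j$-fibers. Let $R\subseteq Q$ be the span of $k$ general rank-one tensors. It is complementary to every $Q_j$.

The integers $s_da_j/a'$, $j<d$, add up to $s_d$. Split $C_d=\bigoplus_{j<d}D_j$ into coordinate subspaces of these dimensions. Then
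\[
Q\otimes C_d=(R\otimes C_d)\oplus\bigoplus_{j<d}(Q_j\otimes D_j).
\]
The first summand is a direct sum of $k$ fibers in the $d$th direction. The summand $Q_j\otimes D_j$ is a direct sum of $j$-fibers, and their number is
\[
\frac{ka'}{a_ds_j}\cdot\frac{s_da_j}{a'}=k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
The lower bound is the parameter count. For the upper bound let $q\coloneqq\lceil n/(aa')\rceil$. By Lemma~\ref{lem:null} and the monotonicity of $r_0$, it suffices to prove
\begin{equation}\label{eq:goal}
r_0(s_1q,\dots,s_dq)\le kq^{d-1}+O(q^{d-2}).
\end{equation}
Write $V_j=C_j\otimes\RR^{q}$, with the basis of $\RR^q$ indexed by $\ZZ_q=\ZZ/q\ZZ$. Then $V$ is the direct sum of the \emph{cells} $(C_1\otimes\dots\otimes C_d)\otimes e_\iota$, $\iota\in\ZZ_q^d$. Call $\iota$ \emph{active} if $\iota_1+\dots+\iota_d=0$. Label the first $dq$ primes as $p_{j,i}$, with $j\in[d]$ and $i\in\ZZ_q$, and put $\theta_\iota\coloneqq\prod_jp_{j,\iota_j}$. These numbers are distinct.

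Take polynomial curves $\gamma_1,\dots,\gamma_k\colon\RR\to C_1\times\dots\times C_d$ of degree at most $d-1$, with components $\gamma_{b,j}$. Let $Z$ consist of the $kq^{d-1}$ tuples
\[
\bigl(\gamma_{b,1}(\theta_\iota)\otimes e_{\iota_1},\dots,\gamma_{b,d}(\theta_\iota)\otimes e_{\iota_d}\bigr),\qquad b\in[k],\quad\iota\text{ active}.
\]

\smallskip
\emph{Inactive cells.} Let $\iota$ be inactive. For each $j$ there is a unique active index $\iota(j)$ that differs from $\iota$ only in position $j$, and the indices $\iota(1),\dots,\iota(d)$ are distinct. In the cell $\iota$, the space $\T(Z)$ contains the fibers
\begin{equation}\label{eq:fibers}
C_j\otimes x^{(j)}\bigl(\gamma_b(\theta_{\iota(j)})\bigr),\qquad j\in[d],\quad b\in[k].
\end{equation}
Using the standard bases of the $C_j$, we obtain $k\sum_js_j=\prod_js_j$ spanning vectors for these fibers. Let $\Delta_\iota$ be their determinant, a polynomial in the coefficients of the curves. The values of the curves at $d$ distinct parameters are arbitrary, so \eqref{eq:fibers} can be made equal to the fibers of Lemma~\ref{lem:cell}. Hence $\Delta_\iota$ is not the zero polynomial. We choose the curves so that no $\Delta_\iota$ vanishes. Then $\T(Z)$ contains every inactive cell.

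\smallskip
\emph{Active cells.} Let $\mathbf 1\in\RR^q$ be the vector of all ones. A standard basis tensor in an active cell $\iota$ has the form $f_1\otimes\dots\otimes f_{d-1}\otimes(c\otimes e_{\iota_d})$, with standard basis vectors $f_j\in V_j$ and $c\in C_d$. It differs from
\begin{equation}\label{eq:active}
f_1\otimes\dots\otimes f_{d-1}\otimes(c\otimes\mathbf 1)
\end{equation}
by $q-1$ basis tensors in inactive cells. The tensors \eqref{eq:active} lie in $O(q^{d-2})$ fibers in the first direction, one for each choice of $f_2,\dots,f_{d-1},c$. So $V$ is the sum of $\T(Z)$ and $O(q^{d-2})$ fibers.

\smallskip
\emph{The sum.} Expand $\sum_bx(\gamma_b(\theta))=\sum_{h=0}^{d(d-1)}\theta^hS_h$. Then
\begin{equation}\label{eq:sum}
F(Z)=\sum_{h=0}^{d(d-1)}S_h\boxtimes G_h,\qquad G_h\coloneqq\sum_{\iota\text{ active}}\theta_\iota^h\,e_\iota ,
\end{equation}
where $\boxtimes$ is the Kronecker product, under which rank is submultiplicative. Each $S_h$ is a combination of at most $s_1\cdots s_d$ basis tensors. Each $G_h$ is obtained from $G_0$ by applying a diagonal matrix in every factor. Finally, with $\omega=\exp(2\pi\sqrt{-1}/q)$,
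\begin{equation}\label{eq:fourier}
G_0=\frac1q\sum_{l\in\ZZ_q}\operatorname{Re}\,\Bigl[\Bigl(\sum_{i\in\ZZ_q}\omega^{li}e_i\Bigr)^{\otimes d}\Bigr].
\end{equation}
Expanding into real and imaginary parts shows that $G_0$ has real rank at most $2^{d-1}q$. Thus $F(Z)$ has real rank $O(q)$, and Lemma~\ref{lem:complete} gives \eqref{eq:goal}.
\end{proof}

Recall that an integer is a \emph{typical rank} if the real tensors of that rank contain a nonempty open set. Every typical rank lies between $N/m$ and $\rmax^\RR$, so Theorems~\ref{thm:all} and~\ref{thm:shape} have the following consequence.

\begin{corollary}
In every format, all typical ranks are within $(d+1)^3m^3$ of the generic rank. For $n\times n\times n$ tensors they are within $O(n)$ of it.
\end{corollary}

\section{Stable decompositions}\label{sec:stable}

In computations, a failure of existence in \eqref{eq:main} shows up as terms that grow without bound while cancelling each other. The decompositions of Section~\ref{sec:shape} come with a uniform bound on the size of their terms.

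\begin{theorem}\label{thm:stable}
Let $V$ have format $(a_1n,\dots,a_dn)$ over $\KK$. For some $r=r_g+O(n^{d-2})$, there is a map $\sigma$ from the unit ball of $V$ to the configurations of size $r$ over $\KK$ such that:
\begin{enumerate}[\upshape (i)]
\item $F(\sigma(A))=A$ whenever $\lVert A\rVert\le1$;
\item $\sigma$ is analytic, and its values and its Lipschitz constant are bounded by $n^{O(1)}$;
\item if the entries of $A$ have rational real and imaginary parts, then $\sigma(A)$ can be computed to accuracy $\delta$ deterministically, in time polynomial in $n$, $\log(1/\delta)$, and the bit size of $A$.
\end{enumerate}
\end{theorem}
\begin{proof}
By padding $A$ with zeros and projecting the resulting vectors, we may work in the format $(s_1q,\dots,s_dq)$. We make the proof of Theorem~\ref{thm:shape} quantitative.

The product of the $\Delta_\iota$ is a nonzero polynomial of degree $O(q^d)$ in a bounded number of variables. So there are admissible curves with integer coefficients of size $O(q^d)$, and exhaustive search finds them in polynomial time. Complete $Z$ to a null spanning configuration $Z_0$ by means of \eqref{eq:active}, \eqref{eq:sum}, and \eqref{eq:fourier}. All coordinates of $Z_0$ are bounded by $n^{O(1)}$. They are rational numbers, or rational multiples of sines and cosines of multiples of $2\pi/q$, and can be computed to any accuracy in polynomial time.

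The differential of $F$ at $Z_0$ has a rational right inverse $L$ of norm $n^{O(1)}$, also computable in polynomial time. Indeed, a preimage of a basis tensor in an inactive cell is found by solving a linear system of bounded size. Its matrix has integer entries of size $n^{O(1)}$ and determinant $\Delta_\iota\ne0$, so Cramer's rule gives the bound. A basis tensor in an active cell is then handled by \eqref{eq:active}.

We may now write $F(Z_0+LY)=Y+Q(Y)$, where $Q$ is a real polynomial map of degree at most $d$, with no constant or linear terms and with coefficients of size $n^{O(1)}$. Choose $\rho=n^{-c}$, with $c$ a large enough integer constant, so that $\lVert dQ\rVert\le1/2$ on the complex ball of radius $2\rho$. For $\lVert A\rVert\le1$, the map
\[
Y\longmapsto\rho A-Q(Y)
\]
is a contraction of this ball with ratio $1/2$. Its fixed point $Y(A)$ is $2\rho$-Lipschitz in $A$, is analytic by the implicit function theorem, and is real when $A$ is real. It satisfies $F(Z_0+LY(A))=\rho A$. Let $\sigma(A)$ be obtained from $Z_0+LY(A)$ by dividing the first vector of each tuple by $\rho$. This proves (i) and (ii).

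For (iii), run the contraction from $Y=0$ for $O(\log n+\log(1/\delta))$ steps, evaluating each step to accuracy $\delta n^{-O(1)}$. Since the ratio is $1/2$, the accumulated rounding error is at most twice that of a single step.
\end{proof}

For $n\times n\times n$ tensors, the excess $O(n)$ over the generic rank in Theorem~\ref{thm:stable} has the optimal order.

\begin{proposition}\label{prop:lower}
Let $V=(\KK^n)^{\otimes d}$ with $n\ge4$. Suppose that $\sigma$ maps a neighborhood of $0\in V$ to configurations of size $r$, is differentiable at $0$, and satisfies $F(\sigma(A))=A$. Then $r\ge N/m+n/4$.
\end{proposition}
\begin{proof}
The configuration $\sigma(0)=(v^1,\dots,v^r)$ is null, and it is spanning by the chain rule. Let $I\coloneqq\{i\mid x(v^i)\ne0\}$ and $z\coloneqq r-\#I$. For $i\notin I$ we have $\dim\T(v^i)\le n\le m/2$. Hence $N\le rm-zm/2$, which settles the case $z\ge n/2$. Assume from now on that $z<n/2$.

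Suppose that for some $j$ a nonzero linear form on $V_j$ vanishes on all $v_j^i$, $i\in I$. Contraction with this form maps each $\T(v^i)$, $i\in I$, into a line. Therefore $n^{d-1}\le r+zn$, and so $r\ge n^{d-1}/2$. Since $N/m\le\frac25n^{d-1}$, we get $r-N/m\ge n^2/10\ge n/4$.

Otherwise, contracting $\sum_{i\in I}x(v^i)=0$ in position $j$ gives $n$ independent linear relations among the $x^{(j)}(v^i)$, $i\in I$. Let $R_j$ be the span of these tensors and let $\ell\coloneqq\max_j\dim R_j$, so that $\ell\le\#I-n$. The span of the $x(v^i)$ has dimension at least $\ell$ and lies in every $V_j\otimes R_j$. Hence $\sum_jV_j\otimes R_j$ has dimension at most $dn\ell-(d-1)\ell=m\ell$. It follows that $N\le m(\#I-n)+zn\le m(r-n)$.
\end{proof}

\section{Applications to best low-rank approximations}\label{sec:approx}

In this section all $n_j=n$. We show that the failure found in \cite{dSL} for $r=2$ persists almost up to the generic rank.

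\begin{theorem}\label{thm:fail}
Let $n\ge6$ and $2\le r\le(n-4)^{d-1}/d-dn$. Then the real tensors in $(\RR^n)^{\otimes d}$ that have no best real rank-$r$ approximation contain a nonempty open set. There is also a tensor in $(\CC^n)^{\otimes d}$ with no best complex rank-$r$ approximation.
\end{theorem}

Combining this with Theorem~\ref{thm:shape} gives the threshold announced in the introduction.

\begin{corollary}\label{cor:threshold}
For every $d\ge3$ there is a constant $C$ such that the following hold for $n\times\dots\times n$ tensors of order $d$.
\begin{enumerate}[\upshape (i)]
\item If $2\le r\le n^{d-1}/d-Cn^{d-2}$, then \eqref{eq:main} has no solution for a set of real tensors of positive volume, and for some complex tensors.
\item If $r\ge n^{d-1}/d+Cn^{d-2}$, then \eqref{eq:main} has a solution, with value zero, for every real or complex tensor.
\end{enumerate}
\end{corollary}

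The mechanism behind Theorem~\ref{thm:fail} is familiar from rank two \cite{dSL,SS}. Two real terms can collide and then continue as a complex conjugate pair, and the collisions form a boundary of the set of real tensors of rank at most $r$. For large $r$ the difficulty is to show that no other family of decompositions, bounded or not, covers up this boundary.

\subsection{Two colliding terms}

We work over $\CC$ in this subsection, with $n$ and $r$ as in Theorem~\ref{thm:fail}. For tuples $v,w$ write
\[
x(v+\varepsilon w)=X_0+\varepsilon X_1+\dots+\varepsilon^dX_d,\qquad x^{(j)}(v+\varepsilon w)=Y_j+\varepsilon Y_j'+O(\varepsilon^2).
\]
For a list of tuples $\xi=(v,w,u^3,\dots,u^r)$ and a scalar $\lambda$, define the polynomial map
\[
\Phi(\xi,\lambda)\coloneqq(X_1+\lambda X_3+\lambda^2X_5+\cdots)+\sum_{i=3}^rx(u^i).
\]
If $\lambda=\varepsilon^2\ne0$, then
\begin{equation}\label{eq:Phi}
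\Phi(\xi,\lambda)=\frac{x(v+\varepsilon w)-x(v-\varepsilon w)}{2\varepsilon}+\sum_{i=3}^rx(u^i).
\end{equation}
So $\Phi$ takes values in the closure $\Sigma_r$ of the set of tensors of rank at most $r$, an irreducible variety of dimension at most $rm$. We attach to $\xi$ the spaces
\begin{gather*}
P\coloneqq\spn\{X_0,X_1,x(u^3),\dots,x(u^r)\},\qquad R_j\coloneqq\spn\{Y_j,Y_j',x^{(j)}(u^3),\dots,x^{(j)}(u^r)\},\\
W\coloneqq\sum_{j=1}^dV_j\otimes R_j .
\end{gather*}
Since $X_1=w_j\otimes Y_j+v_j\otimes Y_j'$ for each $j$, the space $W$ is the image of the differential of $\Phi(\,\cdot\,,0)$ at $\xi$, and $P\subseteq V_j\otimes R_j$.

In the next lemma we specialize the vectors to a proper subspace, in the spirit of Strassen's treatment of generic uniqueness \cite{Str}.

\begin{lemma}\label{lem:wall}
For general $\xi$:
\begin{enumerate}[\upshape (i)]
\item $\dim P=\dim R_j=r$ for all $j$, $\dim W=rm-1$, and $X_3\notin W$;
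\item if $H\subseteq V_j$ is a hyperplane and $M\in\bigotimes_{i\ne j}V_i$ satisfies $H\otimes M\subseteq W$, then $M\in R_j$;
\item $(V_1\otimes R_1)\cap(V_2\otimes R_2)=P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W_0\coloneqq\sum_jV_j\otimes\spn\{Y_j,Y_j'\}$, so that $W=W_0+\sum_i\T(u^i)$. If $v_j,w_j$ are independent for all $j$, choose bases in which $v_j=e_1$ and $w_j=e_2$. Then $X_0$ and the tensors $e_i\otimes Y_j$, $e_i\otimes Y_j'$, with $i\ge2$ and $j\in[d]$, form a basis of $W_0$. Indeed, they span $W_0$, and the only ones with overlapping supports are the $e_2\otimes Y_j'$. These are the rows of the vertex--edge incidence matrix of the complete graph on $d\ge3$ vertices, which are independent. Thus $\dim W_0=2m-1$, and by semicontinuity $\dim W\le rm-1$ for every $\xi$. Comparing supports also shows that $X_3\notin W_0$.

We check (i) and (ii) at a special $\xi$. Take $v_j=e_1$ and $w_j=e_2$, and take the $u_j^i$ general in $\spn\{e_5,\dots,e_n\}$. By Theorem~\ref{thm:BC} and the bound on $r$, the tangent spaces at $u^3,\dots,u^r$ inside $(\CC^{n-4})^{\otimes d}$ are independent. In particular the tensors $x^{(j)}(u^i)$ are independent for each $j$. The full tangent space $\T(u^i)$ is obtained by adding the summands $\spn\{e_1,\dots,e_4\}\otimes x^{(j)}(u^i)$, so the $\T(u^i)$ are independent too. They are supported on indices with at least $d-1$ entries greater than $4$, whereas $W_0$ and $X_3$ are supported on indices with at least $d-1$ entries in $\{1,2\}$. These supports are disjoint, and (i) follows.

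For (ii), the hyperplane $H$ contains a nonzero vector $h\in\spn\{e_3,e_4\}$. Choose $\varphi\in V_j^*$ with $\varphi(h)=1$ that vanishes on all basis vectors other than $e_3,e_4$. Contraction with $\varphi$ annihilates $V_i\otimes R_i$ for $i\ne j$, so it maps $W$ into $R_j$. It maps $h\otimes M$ to $M$, and hence $M\in R_j$.

Condition (i) is Zariski open. On the set where it holds, the failure of (ii) is the image of a closed condition on the hyperplane $H$ and the line spanned by $M$ modulo $R_j$. These data range over a projective bundle, so the image is closed. Thus (i) and (ii) hold for general $\xi$.

For (iii), consider the surjection
\[
\bigoplus_{j=1}^d(V_j\otimes R_j)/P\longrightarrow W/P .
\]
The two sides have dimensions $rd(n-1)$ and $rd(n-1)-1$, so the kernel is a line. It contains $(w_j\otimes Y_j)_{j\in[d]}$, because $\sum_jw_j\otimes Y_j=X_1$. By (i) the sum $W_0+\sum_i\T(u^i)$ is direct, so $P\cap W_0=\spn\{X_0,X_1\}$, and all $d$ components of this kernel element are nonzero. An element $y$ of the intersection in (iii) gives the kernel element $(y,-y,0,\dots,0)$. As $d\ge3$, this must be zero, that is, $y\in P$.
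\end{proof}

By Lemma~\ref{lem:wall}(i), the differential of $\Phi$ at $(\xi,0)$ has rank $rm$, and so $\dim\Sigma_r=rm$. We need the following theorem of Whitney \cite[\S19]{Whi}. If $D$ is an irreducible subvariety of an irreducible complex variety $\Sigma$, then every point $B\in D$ outside a proper subvariety of $D$ is a smooth point of $D$ at which \emph{condition (a)} holds: whenever smooth points $B_\nu$ of $\Sigma$ converge to $B$ and their tangent spaces converge to a space $L$, we have $\T_B(D)\subseteq L$.

\begin{lemma}\label{lem:limit}
Let $\xi$ be general and $B\coloneqq\Phi(\xi,0)$. Suppose that $A_{\nu,1},\dots,A_{\nu,r}$ are tensors of rank at most one whose sum converges to $B$ as $\nu\to\infty$. After passing to a subsequence and reordering the terms:
\begin{enumerate}[\upshape (i)]
\item $A_{\nu,i}\to x(u^i)$ for $i\ge3$, and $A_{\nu,1}+A_{\nu,2}\to X_1$;
\item for $i=1,2$, we have $\lVert A_{\nu,i}\rVert\to\infty$, and the line $\CC A_{\nu,i}$ converges to $\CC X_0$.
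\end{enumerate}
\end{lemma}
\begin{proof}
Neither the hypothesis nor the conclusion is affected by perturbations of the terms that tend to zero. We may therefore assume that $B_\nu\coloneqq\sum_iA_{\nu,i}$ is a smooth point of $\Sigma_r$, and that its tangent space $L_\nu$ is the direct sum of the tangent spaces of the $r$ terms. Let $P_\nu$ be the span of the terms, and let $R_{\nu,j}$ be the span of the terms with their $j$th factors omitted. These spaces have dimension $r$, and
\[
P_\nu\subseteq V_j\otimes R_{\nu,j}\subseteq L_\nu .
\]
Pass to a subsequence along which $P_\nu$, $R_{\nu,j}$, $L_\nu$ converge to spaces $P'$, $R_j'$, $L$.

Whitney's theorem, applied to the closure $D$ of the image of $\Phi(\,\cdot\,,0)$, gives $W\subseteq L$. By Lemma~\ref{lem:wall}(i), $\dim L/W=1$. If $M\in R_j'$, then $V_j\otimes M\subseteq L$, so $H\otimes M\subseteq W$ for some hyperplane $H$. Lemma~\ref{lem:wall}(ii) shows that $R_j'=R_j$, and then Lemma~\ref{lem:wall}(iii) shows that $P'=P$.

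We recover the terms as eigenvectors, as in the classical method of \cite{LRA}. Take general $\alpha,\beta\in V_1^*$ and regard them as contraction maps $P\to R_1$. The first is invertible, and we put $\Theta\coloneqq\alpha^{-1}\beta\colon P\to P$. Each $x(u^i)$ is an eigenvector of $\Theta$, with the simple eigenvalue $\beta(u_1^i)/\alpha(u_1^i)$. Since $v_1,w_1$ are independent, $\Theta$ acts on $\spn\{X_0,X_1\}$ as a nontrivial Jordan block, with eigenvalue $\beta(v_1)/\alpha(v_1)$ and eigenvector $X_0$.

For large $\nu$ the same formula defines an operator $\Theta_\nu$ on $P_\nu$, and the terms $A_{\nu,i}$ form a basis of eigenvectors for it. Identify $P_\nu$ with $P$ by orthogonal projection. Then $\Theta_\nu\to\Theta$. For each eigenvalue of $\Theta$, the spectral projection of $\Theta_\nu$ for the nearby eigenvalues converges to that of $\Theta$. Applying these projections to $B_\nu\to B$ proves (i). Every limit of the lines $\CC A_{\nu,1}$ or $\CC A_{\nu,2}$ is an eigenline of the Jordan block, and so equals $\CC X_0$. Finally, if one of these two terms were bounded along a subsequence, then both would be, and $X_1$ would be a multiple of $X_0$. This proves (ii).
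\end{proof}

\subsection{An open set of failures}

\begin{proof}[Proof of Theorem~\ref{thm:fail}]
Fix a general real $\xi$ and let $B\coloneqq\Phi(\xi,0)$. By \eqref{eq:Phi}, $B$ is a limit of real tensors of rank at most $r$. By Lemma~\ref{lem:limit}, applied to a constant sequence, its complex rank exceeds $r$. This proves the assertion over $\CC$. From now on we work over $\RR$.

We first show that if $B_\nu\to B$ and $\rank B_\nu\le r$, then along a subsequence
\begin{equation}\label{eq:param}
B_\nu=\Phi(\xi_\nu,\lambda_\nu),\qquad\lambda_\nu>0,\qquad(\xi_\nu,\lambda_\nu)\to(\xi,0).
\end{equation}
Apply Lemma~\ref{lem:limit} to real decompositions of the $B_\nu$. The terms with $i\ge3$ can be written as $x(u^i_\nu)$ with $u^i_\nu\to u^i$. For the first two terms, choose $\alpha_j\in V_j^*$ with $\alpha_j(v_j)=1$ and $\alpha_j(w_j)=0$. Suppressing the index $\nu$ on the right, write
\[
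A_{\nu,1}=\mu\,x(y),\qquad A_{\nu,2}=\mu'x(y'),\qquad\alpha_j(y_j)=\alpha_j(y_j')=1 .
\]
Then $y,y'\to v$ and $|\mu|,|\mu'|\to\infty$. Contracting $A_{\nu,1}+A_{\nu,2}\to X_1$ with all the $\alpha_j$ gives $\mu+\mu'\to0$, so after interchanging the two terms we may assume that $\mu>0$. Contracting with all but $\alpha_j$ gives $\mu y_j+\mu'y_j'\to w_j$, and hence $\mu(y-y')\to w$.

Let $y''$ be obtained from $y'$ by multiplying its first vector by $-\mu'/\mu$. Then $A_{\nu,2}=-\mu\,x(y'')$ and $\mu(y'-y'')\to0$. By \eqref{eq:Phi}, we obtain \eqref{eq:param} with
\[
v_\nu\coloneqq\tfrac12(y+y''),\qquad w_\nu\coloneqq\mu(y-y''),\qquad\lambda_\nu\coloneqq(2\mu)^{-2}.
\]

Next we describe the image of $\Phi$ near $B$. By Lemma~\ref{lem:wall}(i), $\Phi$ has its maximal rank $rm$ near $(\xi,0)$, and its restriction to $\lambda=0$ has its maximal rank $rm-1$. By the constant rank theorem, $\Phi$ maps a small neighborhood of $(\xi,0)$ onto a manifold $\mathcal M$ with $\T_B(\mathcal M)=W\oplus\RR X_3$. Locally it maps $\{\lambda=0\}$ onto a hypersurface of $\mathcal M$ with tangent space $W$ at $B$. Let $g$ be a local defining function of this hypersurface, normalized by $dg_B(X_3)=1$. Then $g\circ\Phi$ has the sign of $\lambda$ near $(\xi,0)$.

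Suppose now, for contradiction, that the tensors having a best rank-$r$ approximation are dense. Then we can choose such tensors
\[
A_\nu=B-\tfrac1\nu X_3+o\bigl(\tfrac1\nu\bigr),
\]
with best approximations $B_\nu$. Since $B$ is a limit of tensors of rank at most $r$, we have $\lVert A_\nu-B_\nu\rVert\le\lVert A_\nu-B\rVert$, and so $B_\nu-B=O(1/\nu)$. Pass to a subsequence along which \eqref{eq:param} holds and $\nu(B_\nu-B)$ converges to some $E$. Then $B_\nu\in\mathcal M$ and $g(B_\nu)>0$ for large $\nu$, so
\[
E\in\T_B(\mathcal M),\qquad dg_B(E)\ge0 .
\]

On the other hand, $\lambda_\nu>0$, so all values of $\Phi$ near $(\xi_\nu,\lambda_\nu)$ have real rank at most $r$. By optimality, $A_\nu-B_\nu$ is orthogonal to the image of the differential of $\Phi$ at $(\xi_\nu,\lambda_\nu)$. Multiplying by $\nu$ and passing to the limit, we find that $-X_3-E$ is orthogonal to $\T_B(\mathcal M)$. It also belongs to $\T_B(\mathcal M)$, so $E=-X_3$ and $dg_B(E)=-1$. This is a contradiction.
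\end{proof}

\section{Conclusion}

Counting parameters predicts the rank of a general tensor. We have shown that it also predicts the largest rank, over $\RR$ as well as over $\CC$, with an error that is polynomial in the side lengths in every format and linear for $n\times n\times n$ tensors. For cubical formats the same count locates the threshold for the existence of best approximations. Below it, the almost-everywhere existence theorem of \cite{QML} has no real counterpart at any rank $r\ge2$ outside a window of relative width $O(1/n)$. Above that window, existence holds everywhere over both fields.

We have not determined the maximal rank exactly, and we have made no effort to optimize constants, so the older bounds remain better in small formats. Proposition~\ref{prop:lower} shows that null configurations alone cannot decide whether $\rmax^\CC=r_g$ for large cubical formats. The Hamming code example and \eqref{eq:cube} suggest that the error in Theorem~\ref{thm:all} might be reducible to $O(m)$, which we leave open.

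\end{document}
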